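\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\title[Failure of Sobolev regularity in projective space]
{Failure of Sobolev regularity for $\overline\partial$ on pseudoconvex domains in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\pa}
\newcommand{\ol}{\overline}
\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\cO{\mathcal{O}}
\newcommand\cK{\mathcal{K}}
\newcommand\cC{\mathcal{C}}
\newcommand\cL{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{Claim}{Claim}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
For every $n\geq 4$ and every finite $k$, a pseudoconvex domain in $\CP^n$ with $\cC^k$-smooth boundary is constructed on which a $\opa$-closed $(0,1)$-form, smooth up to the boundary, has no primitive in $W^2$ or in $L^\infty$. No strictly plurisubharmonic function exists near its boundary.
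\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper shows that Kohn's Sobolev estimates for the $\opa$-equation do not pass from $\C^n$ to complex projective space, whatever finite order of smoothness is imposed on the boundary.

We begin with the statement in question. Let $\Omega$ be a relatively compact pseudoconvex domain in a complex manifold, and let $W^s(\Omega)$ be the $L^2$-Sobolev space of order $s$. Suppose that $\pa\Omega$ is smooth and that a strictly plurisubharmonic function exists near $\ol\Omega$. Kohn \cite{K} proved that every $\opa$-closed $(0,1)$-form with coefficients in $W^s(\Omega)$ is then $\opa u$ for some $u\in W^s(\Omega)$. For a fixed $s$, only finitely many derivatives of the boundary enter; see also \cite{H}.

In $\C^n$ the function $|z|^2$ serves for all domains. In $\CP^n$ one has instead the distance $\delta$ to the boundary. Takeuchi \cite{T} showed that $-\log\delta$ is strictly plurisubharmonic. For $\cC^2$-smooth boundaries, Ohsawa and Sibony \cite{OSi1} deduced that so is $-\delta^\eta$ near the boundary for small $\eta>0$, which extends a theorem of Diederich and Fornaess \cite{DiFo}. This gives solvability in $L^2$ and regularity in $W^s$ for small $s$ (\cite{BCh}, \cite{CShW}). Two questions were left open: whether a strictly plurisubharmonic function exists near the boundary, and whether Sobolev estimates of higher order hold. See \cite{CShW}, \cite{FuSh} and \cite{Si}.

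Here is what was known in either direction. Sibony \cite{Si} found strictly plurisubharmonic functions under additional hypotheses, for instance near real algebraic hypersurfaces of $\CP^2$. The $\opa$-equation is irregular on Hartogs triangles in $\CP^2$ (\cite{LSh}, \cite{FuSh}), but their boundaries are not Lipschitz. There are smoothly bounded Stein domains with irregular behavior, such as those of \cite{CSh}, but they lie in other manifolds. Finally, projective spaces contain many compact laminations by holomorphic curves (\cite{G}, \cite{De}, \cite{FoSiW}), and near such a set no function is strictly plurisubharmonic.

This suggests asking whether a compact lamination can lie in the boundary of a pseudoconvex domain of $\CP^n$. We prove that it can.

\begin{MainTheorem}
Let $n\geq 4$ and $k\geq 2$ be integers. There is a pseudoconvex domain $\Omega\subset\CP^n$ with $\cC^k$-smooth boundary that has the following properties.
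\begin{enumerate}
\item[(i)] $\pa\Omega$ contains a nonempty compact set $K$ laminated by holomorphic curves.
\item[(ii)] There is a $\opa$-closed $(0,1)$-form $f$, of class $\cC^\infty$ on a neighborhood of $\ol\Omega$, such that $\opa u=f$ has no solution in $W^2(\Omega)$ and no solution in $L^\infty(\Omega)$.
\end{enumerate}
\end{MainTheorem}

For these domains, both questions have a negative answer.

\begin{Corollary}\label{nopsh}
No neighborhood of $\pa\Omega$ carries a strictly plurisubharmonic function. In particular, $\ol\Omega$ has no Stein neighborhood.
\end{Corollary}

\begin{Corollary}\label{nosob}
For every $s\geq 2$, the Dolbeault cohomology of $\Omega$ with $W^s$ coefficients is nonzero in bidegree $(0,1)$.
\end{Corollary}

The Sobolev order $2$ depends neither on $n$ nor on $k$. The domain does depend on $k$, and our method does not produce a $\cC^\infty$-smooth boundary. It also says nothing about $n=2,3$, or about $W^1$.

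The proof of (ii) resembles the scheme by which Adachi and Brinkschulte \cite{AB} bounded the Diederich--Fornaess index. They take a form of top degree that cannot be exact for a global reason. A volume estimate, which improves with every null direction of the Levi-form, then lets them carry a weighted $L^2$ primitive across the boundary, and a contradiction results. We consider the Fubini--Study form, which has top degree on the leaves of $K$ and cannot have a bounded potential there. Our boundary has $n-2$ null directions along $K$. They provide enough volume to turn a $W^2$ solution into a potential that stays bounded at $K$. No theorem of \cite{AB} is used.

Most of the work lies in building such a boundary. We take for $K$ the limit lamination of a Schottky group. A neighborhood of $K$ carries a flat real line bundle that is nevertheless positive, and our defining function is a plurisubharmonic section of a high power of it. Sections are obtained by Poincar\'e series, which Ghys \cite{G} and Deroin \cite{De} used on laminations. The principle that high powers have sections of high but finite regularity goes back to Ohsawa and Sibony \cite{OSi2}; Adachi \cite{A} showed that in general it cannot be improved to $\cC^\infty$.

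%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on a Schottky lamination}

This section fixes the lamination and embeds it in $\CP^4$. For the facts on Schottky groups, see \cite{M}.

Let $\theta=5^{-8}$, $p_{\pm1}=\pm1$ and $p_{\pm2}=\pm i$. For $j\in\{\pm1,\pm2\}$ put
\[
\gamma_j(z)=p_j+\frac{\theta}{z-p_{-j}},\qquad D_j=\{|z-p_j|\leq\sqrt\theta\}.
\]
Then $\gamma_j^{-1}=\gamma_{-j}$, the map $\gamma_j$ sends $\CP^1\setminus D_{-j}$ onto the interior of $D_j$, and
\begin{equation}\label{contr}
\theta/5\leq|\gamma_j'|\leq\theta\quad\text{on the three discs other than }D_{-j}.
\end{equation}
The group $G$ generated by $\gamma_1,\gamma_2$ is free. We write $|\gamma|$ for the word length. Define
\[
\Lambda_1=\bigcup_jD_j,\qquad \Lambda_{l+1}=\bigcup_j\gamma_j(\Lambda_l\setminus D_{-j}),\qquad\Lambda=\bigcap_l\Lambda_l .
\]
The set $\Lambda_l$ consists of $4\cdot3^{l-1}$ disjoint closed discs of diameter at most $\theta^{l-1}$. Its interior contains $\Lambda_{l+1}$, and each $\gamma_j$ maps $\Lambda_{l+1}$ into $\Lambda_l$. The limit set $\Lambda$ thus has upper box dimension less than $1/10$.

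The group $G$ acts minimally on $\Lambda$. It acts freely and properly discontinuously on $O=\CP^1\setminus\Lambda$, and $\Sigma=O/G$ is a compact Riemann surface of genus $2$. By (\ref{contr}) and Koebe's theorem, for $z$ in a compact subset of $O$ we have, in the spherical metric,
\begin{equation}\label{koebe}
(\theta/5)^{|\gamma|}\lesssim|\gamma'(z)|\lesssim\theta^{|\gamma|},\qquad
|\gamma'(z)|\lesssim\dist(\gamma z,\Lambda).
\end{equation}

Let $G$ act diagonally, and set
\[
S=\{(z,a)\in O\times\CP^1\mid z\neq a\}/G,\qquad K=(O\times\Lambda)/G\subset S .
\]
Then $S$ is a complex surface, and $K$ is compact and laminated by the curves $a=\mathrm{const}$. The leaves are dense, so $K$ is connected. Its upper box dimension is less than $2.1$.

The set $\Pi=\CP^1\setminus\bigcup_j\operatorname{int}D_j$ is a compact fundamental domain in $O$. Its neighborhood
\[
\Pi'=\CP^1\setminus\bigcup_j\{|z-p_j|\leq\sqrt\theta/2\}
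\]
has closure disjoint from $\Lambda_2$. The only identifications within $\Pi'$ are the maps $\gamma_j:R_{-j}\to R_j$ between the four disjoint annuli $R_j=\{\sqrt\theta/2<|z-p_j|<2\sqrt\theta\}$. A small neighborhood $V$ of $K$ in $S$ is therefore obtained from an open subset of $\Pi'\times\Lambda_4$ by gluing $(z,a)$ to $(\gamma_jz,\gamma_ja)$ for $z\in R_{-j}$. We describe sections of line bundles on $V$ as functions of $(z,a)$ with a transformation rule under this gluing, and we shrink $V$ whenever necessary.

We say that $(z,a)$ has \emph{depth} $l$ if $a\in\Lambda_l\setminus\Lambda_{l+1}$. The gluing changes the depth by one, and the points of $K$ have infinite depth.

Let $\cK$ be the pull-back to $S$ of the canonical bundle $K_\Sigma$. We will use the identity
\begin{equation}\label{mobius}
(\gamma z-\gamma a)^2=\gamma'(z)\gamma'(a)(z-a)^2 .
\end{equation}
It shows that, in the frame $dz/(z-a)^2$, the sections of $\cK$ are the functions with $h(\gamma z,\gamma a)=\gamma'(a)h(z,a)$. It also shows that $dz\wedge da/(z-a)^2$ is invariant, so the canonical bundle $K_S$ is trivial.

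\begin{Lemma}\label{embed}
There is a holomorphic embedding of $V$ as a locally closed surface in $\CP^4$ such that $\cO(1)|_V=\cK^4$, and this bundle is topologically trivial. If $E$ is the normal bundle of $V$, then $E^*\otimes\cO(4)$ is generated by finitely many holomorphic sections $\sigma_j$.
\end{Lemma}

\begin{proof}
For $h\,dz^3\in H^0(\Sigma,K_\Sigma^3)$, the function $h(z)(z-a)^6$ represents a section of $\cK^3$. Its transformation rule does not involve $z$. Differentiating in $z$ therefore gives a holomorphic section
\[
\Big(h'(z)+\frac{6h(z)}{z-a}\Big)dz^4
\]
of $\cK^4$. The space $H^0(\Sigma,K_\Sigma^4)$ embeds $\Sigma$. Since $K_\Sigma^3$ has no base point, the new sections determine the fiber coordinate $1/(z-a)$. Together they give an injective immersion of $S$ into $\CP^{11}$.

Consider the lines through two points of $K$ and the planes tangent to $S$ at points of $K$. Their union has Hausdorff dimension less than $7$, so a generic linear subspace of codimension $5$ misses it. Projection from such a subspace is injective on $K$ and immerses $S$ along $K$. Hence it embeds a neighborhood of $K$ in $\CP^4$.

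For $j=1,2$, the transition function $\gamma_j'(a)$ of $\cK$ has a logarithm on each disc of $\Lambda_2$. The annuli $R_j$ are disjoint, so a cut-off in $z$ produces a nowhere vanishing smooth section of $\cK$ on $V$.

Finally, the Euler sequence shows that $W=E\otimes\cO(-1)$ is a rank two quotient of $V\times\C^5$. We have $\det W=K_S\otimes\cO(3)=\cO(3)$. Thus $E^*\otimes\cO(4)=W^*\otimes\det W\cong W$ is globally generated.
\end{proof}

We write $x$ for the homogeneous coordinates of $\CP^4$ and put $\omega=i\pa\opa\log\|x\|^2$. From now on we fix $n\geq4$ and, without loss of generality, $k\geq5$. We set $m=2n$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A special line bundle}

Let $\kappa_j$ be the function on $\Lambda_1$ that equals $-1$ on $D_{-j}$ and $1$ on the other three discs. For real $q$, let $N^q$ be the flat line bundle on $V$ whose sections satisfy
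\[
h(\gamma_jz,\gamma_ja)=\theta^{q\kappa_j(a)}h(z,a).
\]
The transition functions are positive and locally constant. It therefore makes sense to say that a section of $N^q$ is real, positive or plurisubharmonic. If $e^\varphi$ is a positive section, then $\pa\varphi$ is a global form.

In this section $M$ denotes constants that may depend on $n$ and $k$ but not on $q$. The constants implied by $\lesssim$ and $O(\cdot)$ may depend on $q$, unless we say otherwise. No constant depends on $\gamma$ or on the depth.

\begin{Lemma}\label{series}
Let $q$ be a sufficiently large multiple of $4$. There are finitely many $\cC^k$-smooth sections $A_j$ of $N^q\otimes\cO(-m-1)$ on $V$ with no common zero on $K$, such that $\opa A_j$ and its first derivatives are $O(\theta^{ql/2})$ at depth $l$ and vanish on $K$.
\end{Lemma}

\begin{proof}
We first compare $N$ with $\cK$. By (\ref{contr}), the function $\gamma_j'\theta^{-\kappa_j}$ has modulus in $[1/5,5]$ on $\Lambda_2$. For $j=1,2$, multiply its logarithm by a cut-off function. This gives a smooth function $\mu_{\gamma_j}$ on $\CP^1$ with $1/5\leq|\mu_{\gamma_j}|\leq5$ that equals $\gamma_j'\theta^{-\kappa_j}$ on $\Lambda_3$. As $G$ is free, these two functions extend to a cocycle:
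\[
\mu_{\gamma\tilde\gamma}(a)=\mu_\gamma(\tilde\gamma a)\mu_{\tilde\gamma}(a).
\]
Then $\mu_{\gamma_j}=\gamma_j'\theta^{-\kappa_j}$ on $\Lambda_4$ for all four $j$. Hence $\mu_\gamma$ is holomorphic in the interior of $\Lambda_{|\gamma|+3}$. By the chain rule,
\begin{equation}\label{mu}
|\mu_\gamma|\leq5^{|\gamma|},\qquad\|\mu_\gamma^q\|_{\cC^k}\lesssim(5^qM)^{|\gamma|}.
\end{equation}

Next choose distinct points $b_1,\dots,b_8\in\Lambda$, and put
\[
\psi=\frac{dz^4}{\prod_j(z-b_j)},\qquad J_\gamma=\frac{\gamma^*\psi}{\psi},\qquad
\Theta(z,a)=\frac{(z-a)^8}{\prod_j(z-b_j)} .
\]
The differential $\psi$ is holomorphic and nowhere zero on $O$, and its poles are simple. So (\ref{koebe}) gives
\begin{equation}\label{J}
|J_\gamma|\leq C_0\theta^{3|\gamma|}\quad\text{on a neighborhood of }\ol{\Pi'} .
\end{equation}
The function $\Theta$ has no zero on $\Pi'\times\Lambda_2$. By (\ref{mobius}),
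\[
\Theta(\gamma z,\gamma a)=\gamma'(a)^4J_\gamma(z)\Theta(z,a).
\]

Fix $l_0\geq1$ such that $C_0\theta^{5l/2}\leq\theta^l$ for $l\geq l_0$. Let $\mathcal R$ be the space of polynomials in $1/(z-b_1)$ whose degree is at most the number of $\gamma$ with $|\gamma|<l_0$. By (\ref{koebe}), we have $|r\circ\gamma|\lesssim M^{|\gamma|}$ near $\ol{\Pi'}$, uniformly for $r$ in a bounded subset of $\mathcal R$ and independently of $q$. Write $q=4(t+m+1)$ and define, for $r\in\mathcal R$,
\[
A_r(z,a)=\Theta(z,a)^t\sum_{\gamma\in G}\mu_\gamma(a)^qJ_\gamma(z)^t\,r(\gamma z).
\]
Note that $5^4\theta^3=\theta^{5/2}$. By (\ref{mu}), (\ref{J}) and Cauchy's estimates in $z$, the terms with $|\gamma|=l$ have total $\cC^k$-norm
\[
\lesssim M^l\theta^{5tl/2}\lesssim\theta^{ql/2}
\]
when $q$ is large, because $5t/2=5q/8-5(m+1)/2$. So $A_r$ is $\cC^k$-smooth. At depth $l$ the terms with $|\gamma|\leq l-4$ are holomorphic, which proves the assertions about $\opa A_r$. Reindexing the sum gives
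\[
A_r(\gamma_jz,\gamma_ja)=\gamma_j'(a)^{4t}\mu_{\gamma_j}(a)^{-q}A_r(z,a)
=\theta^{q\kappa_j(a)}\gamma_j'(a)^{-4(m+1)}A_r(z,a)
\]
for $a\in\Lambda_4$. Thus $A_r$ is a section of $N^q\otimes\cO(-m-1)$.

It remains to exclude common zeros. Given $z_0\in\Pi$, choose $r\in\mathcal R$ with $r(z_0)=1$ and $r(\gamma z_0)=0$ for $0<|\gamma|<l_0$. Since $\Pi$ is compact and the action is free, $r$ can be taken from a fixed bounded set. For $a\in\Lambda$ we get
\[
\big|\Theta(z_0,a)^{-t}A_r(z_0,a)-1\big|\leq C\sum_{l\geq l_0}M^l\theta^{tl},
\]
where $C$ is independent of $t$, $z_0$ and $a$. The right hand side is less than $1$ for large $t$. So it suffices to let $r$ run through a basis of $\mathcal R$.
\end{proof}

The next function will close up our domain in the direction of $a$.

\begin{Lemma}\label{selfsim}
There are $q_0>0$ and a continuous section $g\geq0$ of $N^{q_0}$ on $V$ that vanishes exactly on $K$ and is smooth and plurisubharmonic outside $K$. At depth $l$, it is comparable to $\theta^{q_0l}$, and its derivatives of order at most $k$ are $O(M^lg)$.
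\end{Lemma}

\begin{proof}
The set $\Lambda_3$ is polynomially convex. So there is a smooth subharmonic function on $\C$ that vanishes on $\Lambda_3$ and is positive and strictly subharmonic elsewhere. (By Runge's theorem, one can take a convergent sum of convex functions of squared moduli of polynomials.) Multiply it by a cut-off function that equals $1$ near $\Lambda_2$ and has support in the interior of $\Lambda_1$. Call the result $g_0$.

Let $F=\gamma_{-j}$ on $D_j$. Then $F^l$ maps each disc of $\Lambda_{l+1}$ onto a disc of $\Lambda_1$, and $g_0\circ F^l$ extends smoothly by zero. Put
\[
g(a)=\sum_{l\geq0}\theta^{q_0l}g_0(F^l(a)).
\]
On $\Lambda_3$ we have $g=\theta^{q_0}g\circ F$, so $g$ defines a section of $N^{q_0}$. It vanishes on $\Lambda$, and the sum is locally finite outside $\Lambda$. On $\Lambda_l\setminus\Lambda_{l+1}$ with $l\geq2$, only two terms survive:
\[
g=\theta^{q_0(l-2)}g_1\circ F^{l-2},\qquad g_1=g_0+\theta^{q_0}g_0\circ F\quad\text{on }\Lambda_2\setminus\Lambda_3 .
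\]
The set where $\Delta(g_0\circ F)<0$ is contained in a compact subset of $\Lambda_2\setminus\Lambda_3$, on which $\Delta g_0>0$. Hence $\Delta g_1\geq0$ if $q_0$ is large. Moreover, $g_1$ is positive on the closure of $\Lambda_2\setminus\Lambda_3$, because $F$ maps $\pa\Lambda_3$ to $\pa\Lambda_2$, where $g_0>0$. The estimates now follow from the chain rule.
\end{proof}

We collect what will be needed later.

\begin{Lemma}\label{data}
For a suitable $q$, there are the following $\cC^k$-smooth sections on $V$:
\begin{enumerate}
\item[(a)] a positive section $e^\varphi$ of $N^{2q}$ with $i\pa\opa\varphi>m\omega$;
\item[(b)] a section $\Phi\geq0$ of $N^{2q}$ that vanishes exactly on $K$, satisfies $i\pa\opa\Phi\gtrsim\Phi\,\omega$, and whose derivatives of order at most $k$ are $O(\Phi^{9/10})$;
\item[(c)] a nowhere vanishing section $y$ of $E^*\otimes N^{2q}$ such that $\opa y$ and its first derivatives are $O(\Phi^{1/2})$.
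\end{enumerate}
\end{Lemma}

\begin{proof}
Let $q\geq2q_0$ be a large multiple of $4$. With the sections of Lemma \ref{series}, put
\[
e^\varphi=\|x\|^{2(m+1)}\sum_j|A_j|^2 .
\]
On $K$ we have $\opa A_j=0$ and $\pa\opa A_j=0$. So $i\pa\opa\varphi\geq(m+1)\omega$ on $K$, and (a) holds nearby.

For (b) we pass to a small power, as in the construction of Diederich--Fornaess exponents (\cite{DiFo}, \cite{OSi1}). Choose $0<\eta\leq1/2$ with $\eta\,i\pa\varphi\wedge\opa\varphi\leq\omega$, and put
\[
\Phi=g^\alpha e^{\eta\varphi},\qquad\alpha=2q(1-\eta)/q_0\geq2 .
\]
This is a section of $N^{2q}$. Outside $K$, we use $i\pa\opa g\geq0$ and complete the square in $\pa g/g$ to get
\[
i\pa\opa\Phi\geq\Phi\Big(\eta\,i\pa\opa\varphi-\frac{\eta^2}{\alpha-1}\,i\pa\varphi\wedge\opa\varphi\Big)\geq\eta(m-1)\Phi\,\omega .
\]
At depth $l$ we have
\begin{equation}\label{size}
\theta^{2ql}\lesssim\Phi\lesssim\theta^{ql},
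\end{equation}
and the derivatives of $\Phi$ of order at most $k$ are $O(M^l\Phi)$. They are thus $O(\Phi^{9/10})$ once $M\theta^{q/10}\leq1$. In particular,
\begin{equation}\label{lip}
\Phi^{1/10}\text{ is Lipschitz in each chart.}
\end{equation}
So these derivatives are $O(\dist(\cdot,K)^9)$, and $\Phi$ is $\cC^k$-smooth across $K$.

For (c), apply Lemma \ref{series} with $2q$ in place of $q$. Multiply the resulting sections by the $\sigma_j$ of Lemma \ref{embed} and by the monomials of degree $m-3$ in $x$. The products generate $E^*\otimes N^{2q}$ along $K$. This bundle has real rank $4$, which exceeds the dimension of $K$. Hence a generic linear combination $y$ of the products has no zero on $K$. At depth $l$, the form $\opa y$ and its first derivatives are $O(\theta^{ql})$, which is $O(\Phi^{1/2})$ by (\ref{size}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
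\section{A special defining function}

The normal exponential map identifies a neighborhood $U$ of $V$ in $\CP^4$ with a neighborhood of the zero section of $E$. We write $\pi:U\to V$ for the projection and $\nu\in E_\pi$ for the normal vector. The flat bundle $N^{2q}$ extends to $U$ by pull-back.

Write the points of $\CP^n$ as $[x:x']$ with $x\in\C^5$ and $x'\in\C^{n-4}$, and regard $\CP^4$ as $\{x'=0\}$. Objects on $\CP^4$ are pulled back by the projection $[x:x']\mapsto[x]$.

\begin{Theorem}\label{domain}
There is a domain $\Omega\subset\CP^n$ with $\cC^k$-smooth boundary such that $K\subset\pa\Omega$ and $\ol\Omega$ projects into $U$. It has plurisubharmonic local defining functions $\rho$.
\end{Theorem}

\begin{proof}
We first treat $n=4$. Define a positive definite hermitian form on $E$ with values in $N^{2q}$ by
\[
Q(\nu)=e^\varphi\|x\|^{-8}\sum_j|\sigma_j(\nu)|^2 .
\]
For $\varepsilon>0$, consider the following real section of $N^{2q}$ on $U$:
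\begin{equation}\label{rho}
\rho_4=Q(\nu)+\Phi\circ\pi-\varepsilon\re y(\nu).
\end{equation}
On $\{\rho_4\leq0\}$ we have $|\nu|\lesssim\varepsilon$ and $\Phi\circ\pi\lesssim\varepsilon^2$. So this set is compact for small $\varepsilon$, and it shrinks to $K$ as $\varepsilon\to0$.

\begin{Claim}
For small $\varepsilon$, the section $\rho_4$ is plurisubharmonic near $\{\rho_4\leq0\}$.
\end{Claim}

Cover $K$ by finitely many holomorphic charts $(w,v)\in\C^2\times\C^2$ in which $V=\{v=0\}$, and use flat frames of $N^{2q}$. We have $\pi=w+O(|v|)$, and $\nu=v+O(|v|^2)$ in the frame $\pa/\pa v$. Therefore
\[
\rho_4=Q_w(v)+\Phi(w)-\varepsilon\re y_w(v)+T_1+\varepsilon T_2+T_3 .
\]
Here $T_1$ and $T_2$ are $\cC^k$-smooth and vanish along $V$ to orders $3$ and $2$, respectively, and $T_3=\Phi\circ\pi-\Phi(w)$.

Denote by $\cL h$ the Levi-form of a function $h$, evaluated on a vector $\xi=(\xi_w,\xi_v)$. We measure all terms in a metric that degenerates along $K$:
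\[
\|\xi\|^2=\lambda^2|\xi_w|^2+|\xi_v|^2,\qquad\lambda^2=|v|^2+\Phi(w).
\]
The implied constants below do not depend on $\varepsilon$.

Since $m>4$, the function $\varphi-4\log\|x\|^2$ is strictly plurisubharmonic in $w$. Hence, for $v\neq0$, the function $Q=Q_w(v)$ satisfies
\[
\cL Q=Q\big(|\pa\log Q(\xi)|^2+\cL\log Q\big)\gtrsim Q|\xi_w|^2 .
\]
If $\xi_w=0$, then $\cL Q=Q_w(\xi_v)$. So $\cL Q$ is positive definite for $v\neq0$. By homogeneity in $v$, we get $\cL Q\gtrsim|v|^2|\xi_w|^2+|\xi_v|^2$. Adding Lemma \ref{data}(b), we obtain
\begin{equation}\label{main}
\cL\big(Q_w(v)+\Phi(w)\big)\gtrsim\|\xi\|^2 .
\end{equation}

By Lemma \ref{data}(c),
\[
|\cL\re y_w(v)|\lesssim\Phi(w)^{1/2}\big(|v||\xi_w|^2+|\xi_w||\xi_v|\big)\lesssim\|\xi\|^2 .
\]
Taylor's formula in $v$ gives $|\cL T_1|\lesssim|v|\,\|\xi\|^2$ and $|\cL T_2|\lesssim\|\xi\|^2$.

For $T_3$ we use Lemma \ref{data}(b) and (\ref{lip}). They show that the derivatives of $\Phi$ of order at most $3$ are $O(\lambda^{9/5})$ at all points within $O(|v|)$ of $w$. The same bound then holds for the derivatives of $T_3$ on the segment from $(w,0)$ to $(w,v)$. Since $T_3$ vanishes for $v=0$, its second derivatives in $w$ are $O(|v|\lambda^{9/5})$. Thus $|\cL T_3|\lesssim\lambda^{4/5}\|\xi\|^2$.

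Near $\{\rho_4\leq0\}$ we have $\lambda\lesssim\varepsilon$. So (\ref{main}) absorbs all the other terms when $\varepsilon$ is small. This proves the Claim.

Next we check smoothness. Let $y^\sharp$ be the section of $E$ dual to $y$ with respect to $Q$. Then $H=4\Phi/Q(y^\sharp)$ is a $\cC^k$-smooth function on $V$, and
\[
\rho_4=Q\big(\nu-\tfrac\varepsilon2y^\sharp\big)+\tfrac14Q(y^\sharp)(H-\varepsilon^2).
\]
Since $k\geq4=\dim_{\mathbb R}V$, Sard's theorem lets us choose $\varepsilon$ so that $\varepsilon^2$ is a regular value of $H$. Then $d\rho_4\neq0$ on $\{\rho_4=0\}$. Indeed, the derivative in $\nu$ vanishes only where $\nu=\varepsilon y^\sharp/2$, and at such a zero of $\rho_4$ we have $H=\varepsilon^2$ and $d\rho_4=Q(y^\sharp)\,dH/4$.

The set $\{\rho_4<0\}$ is a bundle of balls over $\{H<\varepsilon^2\}$. Let $\Omega_4$ be its part over the component that contains the connected set $K$. Over a point of $K$, the origin lies on the boundary of the ball. So $K\subset\pa\Omega_4$, and the case $n=4$ is done.

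Now let $n>4$. For a hermitian metric on $E$ and a large constant $C$, the function $\tilde\varphi=\varphi\circ\pi+C|\nu|^2$ satisfies $i\pa\opa\tilde\varphi>m\omega$ near $K$ in $\CP^4$. We take $\varepsilon$ so small that this holds near $\ol\Omega_4$. Put
\[
\rho=\rho_4+e^{\tilde\varphi}\,\frac{\|x'\|^{2m}}{\|x\|^{2m}},\qquad
\Omega=\{[x:x']\mid[x]\in\Omega_4,\ \rho<0\}.
\]
The new term has a plurisubharmonic logarithm, so $\rho$ is plurisubharmonic. At a boundary point with $x'\neq0$, the derivative of $\rho$ in $x'$ is nonzero. At one with $x'=0$, we have $d\rho=d\rho_4\neq0$. Thus $\Omega$ has the required properties.
\end{proof}

From now on $\varepsilon$ is fixed. The following normal form exhibits the null directions $z$, $a$ and $x'$ of the Levi-form along $K$.

\begin{Lemma}\label{normal}
Every $p\in K$ is the center of holomorphic coordinates $(z,a,\tau,v,x')\in\C^4\times\C^{n-4}$, where the first four are coordinates on $\CP^4$, such that the $z$-axis lies in $K$ and
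\begin{equation}\label{nf}
|\rho+\re\tau|\lesssim\vartheta:=|\tau|^2+|v|^2+|a|^4+\|x'\|^{2m}.
\end{equation}
The size of the charts, the bounds on the coordinate changes and the constant in (\ref{nf}) are uniform in $p$.
\end{Lemma}

\begin{proof}
Start with one of finitely many charts $(z,a,v_1,v_2)$ of $\CP^4$ that extend foliated charts of $V=\{v_1=v_2=0\}$. Translate it so that $p$ is the origin. Since $\opa y$ and its first derivatives vanish on $K$, the Taylor polynomial
\[
y^1=y(z,0)+a\,\frac{\pa y}{\pa a}(z,0)
\]
is holomorphic in $(z,a)$, and $y-y^1=O(|a|^2)$. Put $\tau=\varepsilon y^1(v_1,v_2)$. As $y\neq0$, we can replace one of $v_1,v_2$ by $\tau$; call the other $v$.

By (\ref{lip}), we have $\Phi\circ\pi\lesssim(|a|+|v_1|+|v_2|)^{10}$. Also, $2|a|^2|v_j|\leq|a|^4+|v_j|^2$. Now (\ref{nf}) follows from (\ref{rho}), with $x'$ taken in an affine chart. Uniformity follows from the compactness of $K$.
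\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The $\opa$ equation near the leaves}

By Lemma \ref{embed}, the bundle $\cO(1)$ has a nowhere vanishing $\cC^\infty$-smooth section $e$ on $U$. Put
\[
f=\opa e/e .
\]
This is a smooth $\opa$-closed $(0,1)$-form on a neighborhood of $\ol\Omega$.

\begin{Theorem}\label{nosolution}
The equation $\opa u=f$ on $\Omega$ has no solution in $L^\infty(\Omega)$ or in $W^2(\Omega)$.
\end{Theorem}

Let $\delta$ be the distance to $\pa\Omega$ and $d_K$ the distance to $K$. For $B\geq1$ put
\[
\Gamma_B=\{\zeta\in\Omega\mid d_K(\zeta)\leq B\delta(\zeta)\}.
\]
This set contains a segment of the inner normal at each point of $K$. We say that a function $P$ on $\Omega$ is \emph{bounded at $K$} if
\[
\sup_{B\geq1}\ \limsup_{\zeta\in\Gamma_B,\ d_K(\zeta)\to0}|P(\zeta)|<\infty .
\]
Given $\zeta\in\Gamma_B$ close to $K$, we use the chart of Lemma \ref{normal} centered at a nearest point of $K$. There $\vartheta(\zeta)\lesssim d_K(\zeta)^2\leq B^2\delta(\zeta)^2$, and $-\rho$ is comparable to $\delta$. Hence, as $d_K(\zeta)\to0$ in $\Gamma_B$,
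\begin{equation}\label{cone}
\re\tau(\zeta)\asymp\delta(\zeta),\qquad\vartheta(\zeta)/\re\tau(\zeta)\to0,
\end{equation}
where the constants in $\asymp$ do not depend on $B$. We fix $c_0>0$ such that the charts of Lemma \ref{normal} contain the polydisc of radius $3c_0$.

Theorem \ref{nosolution} rests on the following obstruction.

\begin{Theorem}\label{nopotential}
No smooth real function $P$ on $\Omega$ with $i\pa\opa P\geq\omega$ is bounded at $K$.
\end{Theorem}

\begin{proof}
Suppose that $P$ is such a function. Then
\[
\beta(B)=\limsup_{\zeta\in\Gamma_B,\ d_K(\zeta)\to0}P(\zeta)
\]
is a bounded function of $B\geq1$. Take $\zeta\in\Gamma_B$ close to $K$. Let $\Delta_\zeta$ be the closed disc of radius $c_0$ in the $z$-direction centered at $\zeta$.

Both $\tau$ and $\vartheta$ are constant on $\Delta_\zeta$. By (\ref{nf}) and (\ref{cone}), the disc lies in $\Omega$, and $\delta\gtrsim\delta(\zeta)$ on it. Since the $z$-axis lies in $K$, we also have $d_K\lesssim d_K(\zeta)$ on $\Delta_\zeta$. So $\Delta_\zeta\subset\Gamma_{C_1B}$, with $C_1\geq1$ independent of $B$.

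On $\Delta_\zeta$, the form $\omega$ is bounded below by a fixed positive multiple of $i\,dz\wedge d\ol z$. The mean value inequality gives $\max_{\Delta_\zeta}P\geq P(\zeta)+c_1$, with $c_1>0$ independent of $B$. Therefore
\[
\beta(C_1B)\geq\beta(B)+c_1\quad\text{for all }B\geq1 .
\]
This contradicts the boundedness of $\beta$.
\end{proof}

We can now prove the first theorem of this section.

\begin{proof}[Proof of Theorem \ref{nosolution}]
Let $\opa u=f$ on $\Omega$. Then $u$ is smooth in $\Omega$, and $\exp(-u)\,e$ is a nowhere vanishing holomorphic section of $\cO(1)$. With the Fubini--Study metric on $\cO(1)$, the function
\[
P=2\re u-\log|e|^2
\]
thus satisfies $i\pa\opa P=\omega$. By Theorem \ref{nopotential}, $u$ is not bounded at $K$. In particular, $u\notin L^\infty(\Omega)$.

It remains to show that a solution $u\in W^2(\Omega)$ would be bounded at $K$. Cover $K$ by finitely many balls on which $f$ has a smooth primitive. We may assume that each chart of Lemma \ref{normal} lies well inside one of them. In such a chart, $u$ differs from a smooth function by a holomorphic function $h$, whose $W^2$-norm is bounded independently of the chart.

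Let $c>0$ be small. Consider a point with
\begin{equation}\label{region}
|z|\leq c_0,\qquad\vartheta\leq ct,\qquad t:=\re\tau>0 .
\end{equation}
Around it, take the polydisc with radii
\[
c_0,\quad(ct)^{1/4},\quad ct,\quad(ct)^{1/2},\quad(ct)^{1/2m}
\]
in the variables $z$, $a$, $\tau$, $v$ and the components of $x'$, respectively. On this polydisc we have $\re\tau\geq t/2$ and $\vartheta\lesssim ct$. By (\ref{nf}), it lies in $\Omega$ if $c$ is small enough; we fix such a $c$. Its volume is a constant multiple of
\[
t^{\frac12+2+1+\frac{n-4}{m}}=t^{4-\frac2n}.
\]
The mean value inequality for the second derivatives of $h$ now gives
\begin{equation}\label{second}
|\nabla^2h|\lesssim t^{-2+\frac1n}\quad\text{at all points satisfying (\ref{region}).}
\end{equation}

Let $\zeta\in\Gamma_B$ be so close to $K$ that $|z(\zeta)|\leq c_0$ and $\vartheta(\zeta)\leq\frac c2\re\tau(\zeta)$; see (\ref{cone}). Increase $\tau$ by a real number $t'\in[0,c/4]$ and keep the other coordinates fixed. The resulting segment satisfies (\ref{region}). It ends in a fixed compact subset of $\Omega$, where $h$ and $\nabla h$ are bounded. Integrating (\ref{second}) twice along the segment, we obtain $|h(\zeta)|\leq C$, with $C$ independent of $\zeta$ and $B$. Hence $u$ is bounded at $K$, a contradiction.
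\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}

Only the assembly of the preceding results is left.

\begin{proof}[Proof of Main Theorem]
Let $\Omega$ be the domain of Theorem \ref{domain}, constructed with $\max(k,5)$ in place of $k$. It is pseudoconvex, since it has plurisubharmonic local defining functions. Its boundary contains the compact lamination $K$, which is (i). Assertion (ii) is Theorem \ref{nosolution}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{nopsh} and \ref{nosob}]
A plurisubharmonic function defined near $K$ attains its maximum over $K$ at some point. It is then constant on the leaf through that point, so it is not strictly plurisubharmonic. Since every Stein manifold carries a strictly plurisubharmonic function, Corollary \ref{nopsh} follows.

For $s\geq2$, the form $f$ has coefficients in $W^s(\Omega)$, and $W^s(\Omega)\subset W^2(\Omega)$. By (ii), its class is nonzero. This proves Corollary \ref{nosob}.
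\end{proof}

\end{document}
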